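\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}[section]
\newtheorem{example}{\bf Example}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cla}{\mathcal{A}}
\newcommand{\cll}{\mathcal{L}}
\newcommand{\cle}{\mathcal{E}}
\newcommand{\clm}{\mathcal{M}}
\newcommand{\cln}{\mathcal{N}}
\newcommand{\clj}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
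\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Asymptotically Optimal Control of Closed Queueing Networks\\ from a Second Boundary Value Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Throughput maximization in a closed multiclass queueing network is one of the oldest applications of Harrison's Brownian control problems. Harrison and Wein (1990) solved the Brownian problem for two stations. The multistation problem was formulated, and left unsolved, by Chevalier and Wein (1993). In this work we solve it for any number of stations and prove that the solution yields an asymptotically optimal policy. Service times need only a finite moment of order greater than two, and flexible servers and routing decisions are allowed. With $N$ jobs, the smallest achievable loss of throughput in a balanced network is $\lambda/N+O(N^{-1-\kappa})$ for an explicit $\kappa>0$. Here $\lambda$ is the unique constant for which a Poisson equation $\cll u=\lambda$ has a convex solution whose gradient maps the workload polytope onto the polytope of optimal dual prices. An index policy built from $\nabla u$ attains this loss. For three balanced stations we give $\lambda$ and the policy explicitly in terms of a conformal map. We also show that static priority rules, which are asymptotically optimal for two stations, can all fail to be so for three.

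\medskip\noindent
{\bf AMS 2020 subject classifications:} Primary 60K25, 90B36, 93E20; secondary 35J66, 30C20.

\medskip\noindent
{\bf Keywords:} Closed queueing networks, heavy traffic, Brownian control problems, singular control, second boundary value problem, maximum pressure policies, conformal maps, analytic content.
\end{abstract}

\section{Introduction}

Optimal scheduling rules for networks of queues can rarely be found exactly. Harrison \cite{Har88} proposed to replace a heavily loaded network by a Brownian control problem (BCP), to solve that problem, and to turn the solution into a policy whose asymptotic optimality can then be proved. The difficulty of this program grows with the dimension of the workload process of \cite{HarVan}. In dimension one it has been carried out in considerable generality \cite{BelWil,AtaKum,DaiLin}. In dimension two the basic example is the crisscross network \cite{MSS,BudGho05}. Budhiraja, Liu and Saha \cite{BLS} treated it in a regime where no control is pathwise optimal, using a free boundary obtained in \cite{BudRos}. For general open networks, convergence of discounted value functions was proved in \cite{BudGho12}. Recently Ata, Guang, Harrison and Si \cite{AGHS} proposed policies that use the gradient of a numerically computed value function, and conjectured that these are nearly optimal. One would like a broad class of networks, of arbitrary workload dimension, for which the BCP can actually be solved and the resulting policy justified. We show that closed networks form such a class.

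In a closed network a fixed number $N$ of jobs circulate among the buffers, and the aim is to maximize the long run throughput. This describes a factory that releases a new job whenever one is finished, or a fleet of shared vehicles. When several servers are bottlenecks, random fluctuations starve each of them from time to time, and a fraction of order $1/N$ of the capacity is lost. The problem is to find the best constant and a policy that attains it.

For two stations, Harrison and Wein \cite{HarWei} solved the BCP, which is then one dimensional. They interpreted the solution as a static priority rule and conjectured that this rule is asymptotically optimal. The conjecture was studied by Jin, Ou and Kumar \cite{JOK}, and a form of it was proved by Kumar \cite{Kum}. For more stations, Chevalier and Wein \cite{CheWei} reduced the BCP to the problem of keeping a Brownian motion in a polytope. They did not solve this problem, but used its geometry to propose a static priority rule. For Markovian networks, \cite{JOK} bounds the loss constant by linear programs. Bounds of order $1/N$ for models of shared vehicles are given in \cite{BFL,KanQia}. To our knowledge, neither the optimal constant nor an asymptotically optimal policy has been known for general networks with three or more bottlenecks.

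The goal of this work is to determine both. The first and second moments of the network define a \emph{workload polytope} $P$, a \emph{price polytope} $K$, and the generator $\cll$ of a Brownian motion. For a multiclass network with $d+1$ bottlenecks, $P$ is the polytope of \cite{CheWei} and $K$ is a $d$-dimensional simplex. Our results are as follows.
\begin{itemize}
\item There is exactly one number $\lambda$ for which
\begin{equation}\label{bvp}
\cll u=\lambda\ \text{ in the interior of } P,\qquad \nabla u(P)=K
\end{equation}
has a convex solution (Theorem \ref{thm:pde}). This number is the value of the BCP (Theorem \ref{thm:bcp}). In contrast with \cite{BudRos,BLS}, there is no free boundary.
\item The optimal loss of throughput is $\lambda/N+O(N^{-1-\kappa})$, and it is attained by an index policy given in terms of $\nabla u$ (Theorem \ref{thm:main}). This is our main result.
\item For three balanced stations, in coordinates where the Brownian motion is standard,
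\[
\lambda=\frac{\mathrm{Area}(K)}{\max_\Psi\ \re\int_P\Psi'\,dA},
\]
where $\Psi$ runs over the three parameter family of conformal maps of $P$ onto $K$. The policy is explicit as well (Theorem \ref{thm:formula}).
\item The conjecture of Harrison and Wein does not extend to three stations. In a network with six classes the optimal constant is $1.43\ldots$, while every preemptive static priority rule has a constant of at least $\sqrt3$ (Theorem \ref{thm:hexagon}).
\end{itemize}

A condition that prescribes the image of the gradient is called a \emph{second boundary condition}. It is familiar from optimal transport, and has been studied for several nonlinear equations on smooth uniformly convex domains \cite{Urb,BreWar}. Our domains have corners, and we use no boundary regularity theory. The key observation is that a convex solution of \eqref{bvp} has a bounded Hessian. On polytopes this forces a uniform obliqueness property (Lemma \ref{lem:oblique}). The same property shows that safety stocks can be maintained in the network at negligible cost, even near the corners of $P$.

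Several ingredients come from earlier work. Workload is defined through a dual linear program as in \cite{Har00}. The policy is of maximum pressure type \cite{DaiLin}. Pressures derived from a value function appear in \cite{Mey}, and pressures containing a barrier appear in \cite{KanQia}. The analysis uses perturbed test functions \cite{Kus}, with residual service times included as in \cite{BDM}. Conformal maps were used in \cite{HLS} to compute stationary laws of planar reflected Brownian motions with given directions of reflection. The constant $\lambda$ is also related to the analytic content of approximation theory (Remark \ref{rem:content}).

We consider long run average rewards without holding costs, and our policy is preemptive. We also assume that all optimal fluid plans have the same covariance. This is automatic for multiclass networks. Without it the controller can choose the covariance, and we do not treat that case.

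The rest of the paper has the following plan. Section \ref{sec:model} describes the network and the assumptions, and Section \ref{sec:main} gives the policy and the main results. In Section \ref{sec:bcp} we solve \eqref{bvp} and the BCP. Section \ref{sec:opt} proves asymptotic optimality from three estimates, whose proofs occupy Section \ref{sec:tech}. The appendix contains some facts on linear programs.

We use the following notation. The coordinate vectors of $\RR^n$ are $e_i$, their sum is $\one$, and $\Delta=\conv\{e_1,\dots,e_n\}$. For a polytope $P$ in a Euclidean space $L$, we write $P^\circ$ for its interior in $L$ and $|P|$ for its volume. The normal cone at $z\in P$ is
\[
\cln(z)=\{\bn\in L:\ \bn\cdot(z'-z)\le0\ \text{ for all } z'\in P\}.
\]
The support function of $K$ is $h(w)=\max_{p\in K}p\cdot w$. The letters $c$ and $C$ denote positive constants that may change from line to line.

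\section{Queueing Network Model}\label{sec:model}

\subsection{Network structure}

There are $n$ buffers, finitely many servers, and a finite set $\cla$ of activities. In activity $a$, server $j(a)$ processes a job from buffer $i(a)$. The $k$th such job needs an amount $v_a(k)>0$ of work. When finished it earns a reward $r_a\in\RR$ and moves to buffer $\iota_a(k)$. Each of the sequences $\{v_a(k)\}_{k\ge1}$ and $\{\iota_a(k)\}_{k\ge1}$ is i.i.d., and all these sequences are independent. We write $v_a$ and $\iota_a$ for generic terms, and put $\mu_a=1/\EE v_a$.

The $N$th network contains $N$ jobs, initially placed in an arbitrary way. Its server $j$ works at speed $1+\theta_j/N$, where $\theta_j\in\RR$ is fixed. The choice $\theta=0$ gives a single network with a growing population. General $\theta$ allows nearly balanced loading, as in \cite{HarWei,CheWei}. We take $N$ so large that all speeds lie in $[1/2,2]$.

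\begin{assumption}\label{ass:mom}
There is $m>2$ such that $\EE v_a^m<\infty$ for all $a$.
\end{assumption}

\begin{assumption}\label{ass:irr}
The directed graph on the buffers, with an edge from $i(a)$ to $i'$ whenever $\mathbb{P}(\iota_a=i')>0$, is strongly connected.
\end{assumption}

\subsection{Scheduling control}\label{sec:control}

The possible allocations of effort form the polytope
\[
X=\Big\{x\in\RR_+^{\cla}:\ \sum_{a:\,j(a)=j}x_a\le1\ \text{ for all } j\Big\}.
\]
For $x\in X$ let $x^\theta=(\theta_{j(a)}x_a)_{a\in\cla}$. A policy is an $X$-valued process $x(t)$. Let $S_a$ be the renewal counting process of $\{v_a(k)\}$. The cumulative work, the numbers of completed jobs and the queue lengths are
\[
T(t)=\int_0^t\Big(x(t')+\frac{x^\theta(t')}{N}\Big)dt',\qquad D_a(t)=S_a(T_a(t)),\qquad
Q(t)=Q(0)+\sum_a\sum_{k\le D_a(t)}\big(e_{\iota_a(k)}-e_{i(a)}\big).
\]

A policy is \emph{admissible} if $Q(t)\ge0$ for all $t$ and it is non-anticipating in the following sense. At time zero the controller is given $Q(0)$, the variables $v_a(1)$, and an independent random variable for randomization. When activity $a$ completes its $k$th job, the controller is given $\iota_a(k)$ and $v_a(k+1)$. Simultaneous completions are processed one at a time in a fixed order. Between completions, $x(t)$ is a measurable function of $t$ and of the information received so far.

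Thus service is preemptive-resume, and each activity has at most one partly processed job. An admissible policy may know the size of that job. The policy we propose uses only the current queue lengths.

\subsection{Prices and workload}

Define
\[
\bar r_a=\mu_ar_a,\qquad R_a=\mu_a\big(e_{i(a)}-\EE e_{\iota_a}\big),\qquad Rx=\sum_ax_aR_a .
\]
The static planning problem is
\begin{equation}\label{lp}
\rho=\max\{\bar r\cdot x:\ x\in X,\ Rx=0\}.
\end{equation}
Its maximizers are called \emph{optimal plans}. By linear programming duality, $\rho=\min_yH(y)$, where
\[
H(y)=\max_{x\in X}\,(\bar r\cdot x+y\cdot Rx)=\sum_j\pi_j(y),\qquad
\pi_j(y)=\max_{a:\,j(a)=j}(\bar r_a+y\cdot R_a)^+ .
\]
We regard $y\in\RR^n$ as a vector of buffer prices and $\pi_j(y)$ as the price of server $j$. Adding a multiple of $\one$ to $y$ does not change $H$. If $y$ is not a multiple of $\one$, then by Assumption \ref{ass:irr} some activity $a$ can take a job out of the set of buffers where $y$ is largest, and so $y\cdot R_a>0$. Hence $H$ is coercive on $\one^\perp$, and its minimizers in $\one^\perp$ form a polytope $Y^*$.

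Fix $y_0$ in the relative interior of $Y^*$. Let $L$ be the linear span of $Y^*-y_0$, let $d=\dim L$, and let $\Pi$ be the orthogonal projection of $\RR^n$ onto $L$. The \emph{price polytope} and the \emph{workload polytope} are
\[
K=Y^*-y_0,\qquad P=\Pi\Delta=\conv\{\Pi e_1,\dots,\Pi e_n\}.
\]
Both contain $0$ in their interior relative to $L$. The scaled workload $W(t)=\Pi Q(t)/N$ takes values in $P$.

The random vector $\xi_a=e_{\iota_a}-e_{i(a)}+v_aR_a$ has mean zero. Let $\Gamma_a$ be the covariance matrix of $\Pi\xi_a$, and put $\Sigma(x)=\sum_ax_a\mu_a\Gamma_a$. The following is our heavy traffic assumption.

\begin{assumption}\label{ass:ht}
We have $d\ge1$. The matrix $\Sigma=\Sigma(x^*)$ is the same for all optimal plans $x^*$, and it is positive definite on $L$.
\end{assumption}

For an optimal plan $x^*$ define
\[
\beta=-\Pi R(x^*)^\theta,\qquad \vartheta=\sum_j\theta_j\pi_j(y_0),\qquad
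\cll f=\tfrac12\tr(\Sigma D^2f)+\beta\cdot\nabla f .
\]
By Lemma \ref{lem:lp} below, $\beta$ does not depend on $x^*$. Both $\beta$ and $\vartheta$ vanish when $\theta=0$.

\begin{example}[Multiclass networks]\label{ex:multi}
Suppose that each buffer $i$ has exactly one activity, also denoted $i$, and that the rewards are nonnegative and not all zero. This is the model of \cite{HarWei,CheWei}. Let $\alpha$ be the positive invariant vector of the routing chain, scaled so that the largest of the loads $\sum_{i:\,j(i)=j}\alpha_i/\mu_i$ equals one. The servers with load one are the bottlenecks. The unique optimal plan is $x_i^*=\alpha_i/\mu_i$, and $\rho=\sum_i\alpha_ir_i$.

By complementary slackness, $y\in\one^\perp$ lies in $Y^*$ exactly when
\begin{equation}\label{poisson}
\bar r_i+y\cdot R_i=\pi_{j(i)}\quad\text{for all } i
\end{equation}
for some $\pi\ge0$ that is supported on the bottlenecks and has sum $\rho$. For each such $\pi$, \eqref{poisson} is a Poisson equation for the routing chain with exactly one solution in $\one^\perp$. Thus $K$ is a simplex, and $d+1$ is the number of bottlenecks.

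A nonzero $p\in L$ changes the price of some bottleneck $j$, so $p\cdot R_i\ne0$ for all classes $i$ served by $j$. Also $\mathrm{Var}(p\cdot\xi_i)\ge(p\cdot R_i)^2\,\mathrm{Var}(v_i)$. Hence Assumption \ref{ass:ht} holds whenever there are at least two bottlenecks and each serves some class with a non-constant service time.
\end{example}

\section{Main Results}\label{sec:main}

For an admissible policy $x$ in the $N$th network, let $\overline J^N(x)$ and $\underline J^N(x)$ be the upper and lower limits, as $t\to\infty$, of
\[
\frac1t\,\EE\sum_ar_aD_a(t).
\]
The optimal value is $J^N_*=\sup_x\overline J^N(x)$. The policy and the asymptotics of $J_*^N$ are described by the following boundary value problem.

\begin{theorem}\label{thm:pde}
Let $P$ and $K$ be polytopes in a Euclidean space $L$, with $P^\circ\neq\emptyset$ and $0\in K^\circ$. Let $\Sigma$ be positive definite and $\beta\in L$. There are a number $\lambda$ and a convex function $u\in C^1(P)\cap C^2(P^\circ)$ that satisfy \eqref{bvp}. The number $\lambda$ is unique and positive, and $u$ is unique up to an additive constant. The map $\nabla u$ is Lipschitz on $P$. It is a diffeomorphism of $P^\circ$ onto $K^\circ$, and it maps $\partial P$ onto $\partial K$.
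\end{theorem}

Fix $\kappa\in(0,1/3]$ with $\kappa<1-2/m$, and put
\[
\eps=N^{-\kappa},\qquad b=\frac{N\eps}{(\log N)^2},\qquad g_i(q)=e^{-q_i/b}\log N,\quad q\in\RR^n .
\]

\begin{definition}[Control policy]\label{def:policy}
When the queue length vector is $q$, set the buffer prices to
\[
y(q)=y_0+(1+\eps)\nabla u(\Pi q/N)-g(q).
\]
The index of activity $a$ is $\bar r_a+y(q)\cdot R_a$. The activity is available if $q_{i(a)}\ge|\cla|$. Each server works on an available activity of largest index among its own activities, provided that this index is positive, and idles otherwise. Ties are broken by a fixed rule. We denote the resulting allocation by $x^N(q)$.
\end{definition}

\begin{remark}
The term $\nabla u$ decides which servers are allowed to starve when the workload is near $\partial P$. The term $g$ maintains safety stocks of size $o(N)$. The availability rule ensures that every activity in use has a job of its own, so the policy is admissible.
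\end{remark}

The following is our main result.

\begin{theorem}\label{thm:main}
Suppose that Assumptions \ref{ass:mom}, \ref{ass:irr} and \ref{ass:ht} hold, and let $\lambda$ be as in Theorem \ref{thm:pde}. There is $C<\infty$ such that, for all large $N$ and all initial states,
\[
\rho+\frac{\vartheta-\lambda}{N}-\frac{C}{N^{1+\kappa}}\ \le\ \underline J^N(x^N)\ \le\ J^N_*\ \le\ \rho+\frac{\vartheta-\lambda}{N}+\frac{C}{N^{1+\kappa}} .
\]
\end{theorem}

In particular, if $\theta=0$ and $m>3$, then $J^N_*=\rho-\lambda/N+O(N^{-4/3})$. The next theorem estimates $\lambda$ in every dimension, and computes it for three bottlenecks.

\begin{theorem}\label{thm:formula}
In the setting of Theorem \ref{thm:pde}, let $\beta=0$ and $d=\dim L$.

{\rm(i)} With $\nu$ the outer unit normal of $P$,
\[
\frac d2\Big(\frac{|K|\det\Sigma}{|P|}\Big)^{1/d}\ \le\ \lambda\ \le\ \frac1{2|P|}\int_{\partial P}h(\Sigma\nu)\,dS .
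\]

{\rm(ii)} Suppose that $L=\mathbb C$, that $\Sigma$ is the identity and that $K$ is a triangle. Then
\begin{equation}\label{conformal}
\lambda=|K|\Big/\max_\Psi\ \re\int_P\Psi'\,dA ,
\end{equation}
where the maximum is over conformal bijections $\Psi:P^\circ\to K^\circ$. Let $\Psi$ be a maximizer, let $\phi$ map the unit disk conformally onto $P^\circ$, and put $\psi=\Psi\circ\phi$. Then for $0<|\zeta|<1$,
\begin{equation}\label{schwarz}
\overline{\nabla u(\phi(\zeta))}=\lambda\overline{\phi(\zeta)}+\frac1{2\pi\zeta\psi'(\zeta)}\int_0^{2\pi}\frac{e^{it}+\zeta}{e^{it}-\zeta}\,
\re\Big[\overline{(\psi-\lambda\phi)(e^{it})}\,e^{it}\psi'(e^{it})\Big]dt .
\end{equation}
\end{theorem}

\begin{remark}\label{rem:coord}
For an invertible linear map $A$, replacing $(P,K,\Sigma,\beta)$ by $(AP,(A^{\top})^{-1}K,A\Sigma A^\top,A\beta)$ replaces $u$ by $u\circ A^{-1}$ and preserves $\lambda$. So part (ii) covers every network of Example \ref{ex:multi} with three bottlenecks, $\theta=0$ and nondegenerate $\Sigma$. One such network is the critically loaded crisscross network with Poisson arrivals and room for $N$ customers in total, the arrival stream acting as a third server. For $d=1$ the bounds in (i) coincide and give $\lambda=\Sigma|K|/(2|P|)$. This is the case solved in \cite{HarWei}.
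\end{remark}

\begin{remark}\label{rem:content}
Let $\beta=0$ and let $\Sigma$ be the identity. By Lemma \ref{lem:comp}, $d/(2\lambda)$ is the least $t$ for which some harmonic function $f$ satisfies $w-\nabla f(w)\in tK$ on $P$. With the unit ball in place of $K$, this quantity is known as the \emph{analytic content} of $P$. In that setting the bounds in (i) are known. The surface bound is in \cite{GusKha}. The volume bound is due to Alexander \cite{Ale} in the plane, and to Gardiner, Ghergu and Sj\"odin \cite{GGS} in higher dimensions. Like theirs, our proof uses optimal transport.
\end{remark}

Our last result concerns the following multiclass network. There are three servers $j\in\mathbb Z/3\mathbb Z$, and server $j$ serves two classes $(j,+)$ and $(j,-)$. All service times are exponential with mean one, all rewards equal $1/3$, and $\theta=0$. After service, a job of class $(j,\pm)$ moves to server $j\pm1$ with probability $2/3$ and otherwise stays at $j$. In either case it receives a new sign by a fair coin toss. Here $\rho=1$, and the average reward is the average utilization of the servers. We write $(z)_k=z(z+1)\cdots(z+k-1)$.

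\begin{theorem}\label{thm:hexagon}
For this network, $N(1-J^N_*)$ converges to
\[
\lambda=\frac{\Gamma(1/3)^2\,\Gamma(1/6)}{8\pi\,\Gamma(5/6)\,\sigma}\in(1.437,\,1.440),\qquad\text{where}\quad
\sigma=\sum_{k\ge0}\frac{(-1)^k(2/3)_{2k}\,(1/3)_k}{(2k)!\;k!\;(6k+1)} .
\]
Every preemptive static priority rule $x$ satisfies $\liminf_{N\to\infty}N(1-\overline J^N(x))\ge\sqrt3$.
\end{theorem}

\section{Brownian Control Problem and the Second Boundary Value Problem}\label{sec:bcp}

Formally, the process $t\mapsto W(N^2t)$ is a Brownian motion with drift $\beta$ and covariance $\Sigma$, minus the control $N\int_0^t\Pi Rx(N^2t')\,dt'$. We will see in Lemma \ref{lem:lp} that an allocation $x$ loses reward at rate at least $h(\Pi Rx)$. This suggests the following workload form of the BCP.

\begin{definition}\label{def:bcp}
Let $B$ be a Brownian motion in $L$ with generator $\cll$ and $B(0)=0$, on some filtered probability space, and let $w\in P$. A control is an adapted right continuous process $U$ of locally bounded variation, with $U(0-)=0$, such that $w+B(t)-U(t)\in P$ for all $t$. The BCP is to minimize
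\[
\limsup_{t\to\infty}\ \frac1t\,\EE\int_{[0,t]}h\Big(\frac{dU}{d|U|}\Big)\,d|U| .
\]
\end{definition}

For a balanced multiclass network this is, up to a linear change of coordinates, the problem of \cite{CheWei}. Throughout this section the data are as in Theorem \ref{thm:pde}. A \emph{solution} means a pair $(\lambda,u)$ that satisfies \eqref{bvp}, with $u\in C^1(P)\cap C^2(P^\circ)$ convex.

\subsection{Proof of Theorem \ref{thm:pde}}

\begin{lemma}\label{lem:exist}
There is a solution for which $u$ extends to a convex $C^1$ function on $L$ with gradient in $K$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the set of convex functions $f$ on $L$ such that $f(w)-f(z)\le h(w-z)$ for all $w,z$. Equivalently, all subgradients of $f$ lie in $K$. Define
\[
\clm_tf(w)=\EE f(w+B(t)),\qquad \cle f(w)=\min_{z\in P}\{f(z)+h(w-z)\}.
\]
Both operators map $\mathcal C$ into itself, commute with the addition of constants, and are continuous on $\mathcal C$ for locally uniform convergence. For $f\in\mathcal C$ we have $\cle f\ge f$, with equality on $P$. Hence $\cle^2=\cle$.

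The set $\{f\in\mathcal C:f(0)=0\}$ is convex and compact. Apply the Schauder--Tychonoff theorem to the map $f\mapsto\cle\clm_tf-\cle\clm_tf(0)$. For each $t>0$ we obtain $f_t$ in this set and $\lambda_t\in\RR$ with $\cle\clm_tf_t=f_t+t\lambda_t$. It follows that $\cle f_t=f_t$ and
\begin{equation}\label{scheme}
t^{-1}(\clm_tf_t-f_t)\le\lambda_t\ \text{ on } L,\qquad\text{with equality on } P .
\end{equation}

Along a sequence $t\to0$ we have $f_t\to u\in\mathcal C$, and $\cle u=u$. Moving $\clm_t$ onto a test function shows that the left side of \eqref{scheme} converges to $\cll u$ as a distribution. Test functions supported in $P^\circ$ show that $\lambda_t$ converges to some $\lambda$. Thus $\cll u\le\lambda$ on $L$ and $\cll u=\lambda$ on $P^\circ$. In particular $u$ is smooth in $P^\circ$.

Since $u$ is convex, $D^2u$ is a positive semidefinite matrix of measures. It satisfies $\tr(\Sigma D^2u)\le2\lambda-2\beta\cdot\nabla u\le C$. So $D^2u$ is bounded, and $u\in C^{1,1}(L)$.

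It remains to show that $K\subset\nabla u(P)$. Given $p\in K$, let $z_p$ minimize $u(z)-p\cdot z$ over $P$. Since $u=\cle u$ and $h(w-z)\ge p\cdot(w-z)$,
\[
u(w)-p\cdot w\ge\min_{z\in P}\{u(z)-p\cdot z\}\qquad\text{for all } w\in L .
\]
So $z_p$ is a minimizer over all of $L$, and $\nabla u(z_p)=p$.
\end{proof}

\begin{lemma}\label{lem:oblique}
Every solution has the following properties.
\begin{itemize}
\item[\rm(i)] $D^2u$ is bounded, and $|\nabla u(z')-\nabla u(z)|^2\le C\,(\nabla u(z')-\nabla u(z))\cdot(z'-z)$ for $z,z'\in P$.
\item[\rm(ii)] {\rm(Obliqueness)} If $z\in P$, $\bn\in\cln(z)$ and $\nabla u(z)+\bn\in K$, then $\bn=0$.
\item[\rm(iii)] $D^2u$ is positive definite in $P^\circ$. The map $\nabla u$ is a diffeomorphism of $P^\circ$ onto $K^\circ$ and maps $\partial P$ onto $\partial K$. Also $\lambda>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Convexity, the equation and the boundedness of $\nabla u$ give $0\le D^2u\le CI$. For $z,z'\in P^\circ$ we have $\nabla u(z')-\nabla u(z)=A(z'-z)$, where $A$ is the average of $D^2u$ over the segment between them. The inequality follows from $A^2\le CA$, and it extends to $P$ by continuity.

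(ii) Since $\nabla u(P)=K$, there is $z'\in P$ with $\nabla u(z')=\nabla u(z)+\bn$. By (i), $|\bn|^2\le C\,\bn\cdot(z'-z)\le0$.

(iii) For a unit vector $e$, the function $e\cdot D^2u\,e$ is nonnegative and is annihilated by $\cll$. If it vanished at an interior point, it would vanish identically by the strong maximum principle. Then $D^2u\,e=0$ and $e\cdot\nabla u$ would be constant, which is impossible because $K^\circ\ne\emptyset$. So $D^2u$ is positive definite, $\nabla u$ is injective and open on $P^\circ$, and $\nabla u(P^\circ)\subset K^\circ$.

If $z\in\partial P$, then $\cln(z)$ contains arbitrarily short nonzero vectors, so $\nabla u(z)\in\partial K$ by (ii). As $\nabla u(P)=K$, the mapping properties follow. Evaluating the equation at the interior point where $\nabla u=0$ gives $\lambda>0$.
\end{proof}

\begin{lemma}\label{lem:comp}
Let $(\lambda,u)$ be a solution. If $f\in C^1(P)\cap C^2(P^\circ)$ satisfies $\nabla f(P)\subset K$ and $\cll f\ge\lambda$ in $P^\circ$, then $f-u$ is constant. Consequently
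\begin{equation}\label{variational}
\lambda=\max\Big\{\inf_{P^\circ}\cll f:\ f\in C^1(P)\cap C^2(P^\circ),\ \nabla f(P)\subset K\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $d_1,\dots,d_k$ be the affine functions that give, on $P$, the distances to the hyperplanes of its facets. Put $\chi=c_0\delta\sum_{l}e^{-d_l/\delta}$. For small $c_0>0$ we have $\nabla\chi(P)\subset K^\circ$ for every $\delta>0$. On $\partial P$ we have $\cll\chi\ge c/\delta-C$. Fix $\delta$ so that $\cll\chi>\lambda$ on $\partial P$.

For $\eta>0$, let $z_\eta$ minimize $(1+\eta)u-f-\eta\chi$ over $P$. The first order condition gives $\bn\in\cln(z_\eta)$ with
\[
\nabla u(z_\eta)+\bn=\frac{\nabla f(z_\eta)+\eta\nabla\chi(z_\eta)}{1+\eta}\in K^\circ .
\]
By Lemma \ref{lem:oblique}, $\bn=0$ and $z_\eta\in P^\circ$. The second order condition then gives $(1+\eta)\lambda-\cll f(z_\eta)-\eta\cll\chi(z_\eta)\ge0$, so $\cll\chi(z_\eta)\le\lambda$. Thus all the points $z_\eta$ lie in one compact subset of $P^\circ$.

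Letting $\eta\to0$, we see that $u-f$ attains its minimum over $P$ at an interior point. Since $\cll(u-f)\le0$, the function $u-f$ is constant.
\end{proof}

Given two solutions, apply Lemma \ref{lem:comp} with $f$ the one that has the larger constant. This proves uniqueness. Together with Lemmas \ref{lem:exist} and \ref{lem:oblique}, it proves Theorem \ref{thm:pde}. \qed

\medskip
We will often use the \emph{dilation} of a function $f$ on $P$ by a factor $1+\eta$. Taking the origin in $P^\circ$, this is the function $(1+\eta)f(w/(1+\eta))$ on $(1+\eta)P$. Its gradient has the same range as $\nabla f$. The dilation of $u$ is smooth near $P$, and $\cll$ applied to it equals $\lambda+O(\eta)$.

\subsection{Solution of the Brownian control problem}

\begin{theorem}\label{thm:bcp}
For every initial point, the value of the BCP is $\lambda$. It is approached by controls that act only when the state is on $\partial P$.
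\end{theorem}

\begin{proof}
Let $f$ be the dilation of $u$ by $1+\eta$. Since $\nabla f\in K$, the decrease of $f$ caused by a control is at most the cost of that control. By It\^o's formula, the expected cost up to time $t$ is at least $(\lambda-C\eta)t-C$. So the value is at least $\lambda$.

For the converse, whenever the state is at a point $z\in\partial P$, move it to a minimizer $z'$ of $h(z-z')+(1+\eta)u(z')$ over $P$. All subgradients of $h$ lie in $K$, so $\nabla u(z')+\bn\in K/(1+\eta)$ for some $\bn\in\cln(z')$. By Lemma \ref{lem:oblique}, $\bn=0$, and $z'$ lies in a compact subset of $P^\circ$ that depends only on $\eta$. Hence the jump times do not accumulate. Also $z'$ is unique by strict convexity, so it depends continuously on $z$.

By minimality, $h(z-z')\le(1+\eta)(u(z)-u(z'))$. It\^o's formula between jumps shows that the expected sum of the differences $u(z)-u(z')$ up to time $t$ is $\lambda t+O(1)$. So this control has cost at most $(1+\eta)\lambda$.
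\end{proof}

\subsection{Proof of Theorem \ref{thm:formula}}

(i) The divergence theorem gives $2\lambda|P|=\int_{\partial P}\nabla u\cdot\Sigma\nu\,dS$, which implies the upper bound.

For the lower bound we use optimal transport between the uniform laws on $P$ and $K$. By \cite{Bre,McC}, there is a convex function $f$ on $P^\circ$ such that almost everywhere $\nabla f\in K$ and the absolutely continuous part of $D^2f$ has determinant $|K|/|P|$. The singular part of $D^2f$ is positive semidefinite. So the arithmetic-geometric mean inequality gives $\cll f\ge\frac d2(|K|\det\Sigma/|P|)^{1/d}$ as distributions. Dilate $f$ by $1+\eta$, mollify, apply \eqref{variational}, and let $\eta\to0$.

\medskip
(ii) Let $\Psi:P^\circ\to K^\circ$ be conformal. It extends to a homeomorphism of $P$ onto $K$. By reflection it is analytic across $\partial P$ except at finitely many points. Near such a point $z_0$ we have $|\Psi'(z)|=O(|z-z_0|^{\alpha-1})$ for some $\alpha>0$. The vector field $\overline{\Psi'}\,\nabla u$, with the product taken in $\mathbb C$, has divergence $\re\Psi'\cdot\tr D^2u=2\lambda\re\Psi'$.

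Remove small disks around the exceptional points, apply the divergence theorem, and let the radii tend to zero. Since $\Psi'\nu/|\Psi'|$ is the outer normal $\nu_K$ of $K$ at the image point, we get
\begin{equation}\label{green}
2\lambda\,\re\int_P\Psi'\,dA=\int_{\partial P}\nabla u\cdot(\Psi'\nu)\,dS=\int_{\partial K}(\nabla u\circ\Psi^{-1})\cdot\nu_K\,dS\le\int_{\partial K}h(\nu_K)\,dS=2|K| .
\end{equation}
Equality holds exactly when $\nabla u\circ\Psi^{-1}$ maps each side of $K$ into itself. We now construct a map with this property.

Let $p_1,p_2,p_3$ be the vertices of $K$, and let $E_j$ be the closed side opposite $p_j$. Choose $z_j\in\partial P$ with $\nabla u(z_j)=p_j$. The fiber of $\nabla u$ over $p$ is convex, because it is the intersection of $P$ with the set of minimizers on $L$ of $u(z)-p\cdot z$, for the extension in Lemma \ref{lem:exist}. A continuous surjection between compact sets with connected fibers has connected preimages of closed connected sets. So $(\nabla u)^{-1}(E_j)$ is a connected subset of $\partial P$. It omits $z_j$ and contains the other two chosen points. It therefore contains the arc between those points that avoids $z_j$.

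Let $\Psi$ be the conformal or anticonformal bijection with $\Psi(z_j)=p_j$ for all $j$. It maps the same arc onto $E_j$. Thus $\nabla u\circ\Psi^{-1}$ maps each side into itself. In particular $\Psi$ and $\nabla u$ are homotopic as maps from $\partial P$ to $\partial K$. For $z_0\in P^\circ$ and $z\in\partial P$, Lemma \ref{lem:oblique} gives $(\nabla u(z)-\nabla u(z_0))\cdot(z-z_0)>0$. Hence both maps have degree $+1$, and $\Psi$ is conformal. This proves \eqref{conformal}.

Finally let $\Psi$ be any maximizer. The function $F(z)=\overline{\nabla u(z)}-\lambda\bar z$ is bounded, and it is holomorphic because $\tr D^2u=2\lambda$. For $|\zeta|=1$, equality in \eqref{green} shows that $\nabla u(\phi(\zeta))$ and $\psi(\zeta)$ lie on a common side of $K$. Apart from finitely many $\zeta$, the vector $\zeta\psi'(\zeta)$ is normal to that side. Therefore
\[
\re\big[F(\phi(\zeta))\,\zeta\psi'(\zeta)\big]=\re\big[\overline{(\psi-\lambda\phi)(\zeta)}\,\zeta\psi'(\zeta)\big]\qquad\text{for almost all }|\zeta|=1 .
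\]
The function in brackets on the left belongs to the Hardy space $H^1$ and vanishes at $0$. The Schwarz integral formula now gives \eqref{schwarz}. \qed

\section{Proof of asymptotic optimality}\label{sec:opt}

In this section and the next, the assumptions of Theorem \ref{thm:main} are in force. For a process $\varphi$ write
\[
\av{\varphi}=\frac1t\,\EE\int_0^t\varphi(t')\,dt' .
\]
All estimates are for $N$ large and for $t$ large depending on $N$. Constants do not depend on $N$, $t$, the initial state or the policy.

The \emph{loss rate} of an allocation $x\in X$ is
\[
\ell(x)=\rho-\bar r\cdot x-y_0\cdot Rx\ \ge0 .
\]
The following lemma is proved in the appendix.

\begin{lemma}\label{lem:lp}
There is a linear map $G$ from $\RR^n$ to the symmetric matrices on $L$ such that, for all $x\in X$ and $y\in\RR^n$:
\begin{itemize}
\item[\rm(i)] $p\cdot Rx\le\ell(x)$ for all $p\in K$, and $|\Pi Rx|\le C\ell(x)$;
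\item[\rm(ii)] $|\Pi Rx^\theta+\beta|+|\bar r\cdot x^\theta+y_0\cdot Rx^\theta-\vartheta|\le C\ell(x)$;
\item[\rm(iii)] $|\Sigma(x)-\Sigma-G(Rx)|\le C\ell(x)$;
\item[\rm(iv)] $H(y)-\rho\ge c\,\dist(y-y_0,\,K+\RR\one)$.
\end{itemize}
\end{lemma}

We first express the reward through $\ell$. Since $T_a(t)\le2t$, the functional law of large numbers and the uniform integrability of $S_a(2t)/t$ give
\[
t^{-1}\EE|D_a(t)-\mu_aT_a(t)|\to0,\qquad t^{-1}\EE|Q(t)-Q(0)+RT(t)|\to0
\]
as $t\to\infty$, uniformly over policies. As $Q$ is bounded, the average reward differs by $o(1)$ from $t^{-1}\EE[\bar r\cdot T(t)+y_0\cdot RT(t)]$. By Lemma \ref{lem:lp}(ii),
\begin{equation}\label{reward}
\frac1t\,\EE\sum_ar_aD_a(t)=\rho+\frac\vartheta N-\big(1+O(N^{-1})\big)\av{\ell(x)}+O(N^{-2}).
\end{equation}

Next we correct the queue lengths by truncated residual service times. Let $s=b/\log N$. If the current job of activity $a$ has size $v$ and has received an amount $v'$ of work, put $V_a=(v\wedge s-v')^+$. Define
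\[
Z=Q+\sum_aV_aR_a,\qquad \widetilde W=\Pi Z/N .
\]
Then $|Z-Q|\le Cs$ and $|\widetilde W-W|=o(\eps)$. So $\widetilde W$ stays in the open $\eps$-neighborhood $P^\eps$ of $P$. This remains true at the intermediate steps of simultaneous completions, where $Q$ is within a bounded distance of $N\Delta$.

The proof rests on the next three results, which are proved in Section \ref{sec:tech}. The first says that every policy approximately satisfies the stationarity relation of the BCP.

\begin{theorem}\label{thm:bar}
Let $f\in C^4(P^\eps)$ satisfy $|\nabla f|\le C_0$ and $|D^kf|\le C_0\eps^{2-k}$ for $k=2,3,4$. Then for every admissible policy,
\[
\big|\av{\cll f(\widetilde W)}-N\av{\nabla f(\widetilde W)\cdot Rx}\big|\le C\eps\big(1+N\av{\ell(x)}\big),
\]
where $C$ depends on $f$ only through $C_0$.
\end{theorem}

The other two concern the safety stock term $g$.

\begin{lemma}\label{lem:drift}
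For every state $q$, the allocation $x=x^N(q)$ satisfies
\[
\ell(x)\le(1+\eps)\nabla u(\Pi q/N)\cdot Rx-g(q)\cdot Rx-c|g(q)|+CN^{-2}.
\]
\end{lemma}

\begin{lemma}\label{lem:barrier}
For every admissible policy,
\[
-\av{g(Q)\cdot Rx}\le\frac{C}{\log N}\av{|g(Q)|}+\frac{C\eps}N .
\]
\end{lemma}

Applied to the solution of \eqref{bvp}, Theorem \ref{thm:bar} gives an approximate conservation law.

\begin{corollary}\label{cor:identity}
For every admissible policy,
\[
\big|N\av{\nabla u(W)\cdot Rx}-\lambda\big|\le C\eps\big(1+N\av{\ell(x)}\big).
\]
\end{corollary}

\begin{proof}
Let $f$ be the dilation of $u$ by $1+C_1\eps$. Choose $C_1$ so that, for $w\in P^\eps$, the point $w/(1+C_1\eps)$ lies in $P$ at distance at least $\eps$ from $\partial P$. The entries of $D^2u$ are bounded and are annihilated by $\cll$. Interior derivative estimates therefore show that $f$ satisfies the hypotheses of Theorem \ref{thm:bar}.

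Moreover $\cll f=\lambda+O(\eps)$, and $|\nabla f(\widetilde W)-\nabla u(W)|\le C\eps$ because $\nabla u$ is Lipschitz. Both gradients lie in $L$. So by Lemma \ref{lem:lp}(i), replacing one by the other changes $N\av{\nabla f\cdot Rx}$ by at most $C\eps N\av{\ell(x)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For any admissible policy, $\nabla u(W)\cdot Rx\le\ell(x)$ by Lemma \ref{lem:lp}(i). Corollary \ref{cor:identity} then gives $N\av{\ell(x)}\ge\lambda-C\eps$. By \eqref{reward}, this proves the upper bound on $J_*^N$.

For the policy $x^N$, average the inequality of Lemma \ref{lem:drift} and apply Lemma \ref{lem:barrier}. Since $C/\log N<c$ for large $N$, we obtain
\[
N\av{\ell(x)}\le(1+\eps)N\av{\nabla u(W)\cdot Rx}+C\eps .
\]
Corollary \ref{cor:identity} now gives $N\av{\ell(x)}\le\lambda+C\eps$. By \eqref{reward}, this proves the lower bound on $\underline J^N(x^N)$.
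\end{proof}

The same argument shows that an asymptotically optimal policy has to use the whole workload polytope.

\begin{proposition}\label{prop:confine}
Let $P'\subset P$ be a polytope with nonempty interior, and let $\lambda'$ be the constant of Theorem \ref{thm:pde} with $P'$ in place of $P$. If a sequence of admissible policies satisfies
\[
\lim_{N\to\infty}\limsup_{t\to\infty}\av{\dist(W,P')}=0,
\]
then $\liminf_N N(\rho-\overline J^N)\ge\lambda'-\vartheta$. If $P'\ne P$, then $\lambda'>\lambda$.
\end{proposition}

\begin{proof}
Extend the solution for $P'$ to $L$ as in Lemma \ref{lem:exist}. Dilate it by $1+\eta$ about an interior point of $P'$, and mollify. This gives a smooth function $f$ on $L$, independent of $N$, with $\nabla f\in K$ everywhere and $\cll f\ge\lambda'-C\eta$ on a neighborhood of $P'$. Since $\cll f$ is bounded near $P$, the hypothesis gives $\liminf_N\liminf_t\av{\cll f(\widetilde W)}\ge\lambda'-C\eta$. The first claim follows from Theorem \ref{thm:bar}, Lemma \ref{lem:lp}(i) and \eqref{reward}, on letting $\eta\to0$.

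If $\lambda\ge\lambda'$, Lemma \ref{lem:comp} shows that the restriction of $u$ is the solution for $P'$. Then $\nabla u(\partial P')\subset\partial K$. So $\partial P'$ does not meet $P^\circ$, and $P'=P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hexagon}]
\emph{The data.} The routing matrix is doubly stochastic, so $x_i^*=1/2$ for all $i$. We work in the plane $\{w\in\RR^3:w_1+w_2+w_3=0\}$. Put
\[
p_j=e_j-\tfrac13(1,1,1),\qquad M_{(j,\pm)}=\tfrac43p_j+\tfrac23p_{j\pm1}.
\]
The average of $M_{(j,+)}$ and $M_{(j,-)}$ is $p_j$. Hence for $i=(j,\pm)$,
\[
\EE M_{\iota_i}=\tfrac13p_j+\tfrac23p_{j\pm1}=M_i-p_j .
\]
So $y_i=p\cdot M_i$ solves \eqref{poisson} with $\pi=p+\frac13(1,1,1)$. By Remark \ref{rem:coord}, we may take $K=\conv\{p_1,p_2,p_3\}$ and $P=\conv\{M_i\}$.

The triangle $K$ is equilateral, with circumradius $\sqrt{2/3}$ and area $\sqrt3/2$. The points $M_i$ are the permutations of $(\frac23,0,-\frac23)$. Thus $P$ is a regular hexagon with circumradius $\sqrt{8/9}$, the points $p_j$ are the midpoints of alternate edges, and $|K|/|P|=3/8$.

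In these coordinates $\Pi\xi_i$ becomes $(M_{\iota_i}-\EE M_{\iota_i})+(v_i-1)p_j$. Its second moment is $(\frac89-\frac29)+\frac23=\frac43$. Hence $\tr\Sigma=4$, and $\Sigma=2I$ by rotational symmetry.

\emph{The optimal constant.} By uniqueness, $\nabla u$ commutes with permutations of the coordinates. In particular $\nabla u(0)=0$. The fiber of $\nabla u$ over $p_j$ is a convex subset of $\partial P$ that is symmetric about the line $\RR p_j$. So it contains $p_j$ or $-p_j$, and monotonicity of $\nabla u$ excludes $-p_j$. By the proof of Theorem \ref{thm:formula}(ii), the conformal map $\Psi$ that fixes $p_1,p_2,p_3$ is a maximizer. As $\Sigma=2I$, we have $\lambda=2|K|/\re\int_P\Psi'\,dA$.

Identify the plane with $\mathbb C$ so that the $p_j$ are positive multiples of the cube roots of unity. Then $\Psi=\psi\circ\phi^{-1}$, where $\psi$ and $\phi$ are the Schwarz--Christoffel maps with $\psi(0)=\phi(0)=0$ and
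\[
\psi'(\zeta)=\frac{\sqrt{2/3}}{\varrho_3}(1-\zeta^3)^{-2/3},\qquad
\phi'(\zeta)=\frac{\sqrt{8/9}}{\varrho_6}(1+\zeta^6)^{-1/3}.
\]
Here $\varrho_k=\int_0^1(1-t^k)^{-2/k}dt=\Gamma(\frac1k)\Gamma(1-\frac2k)/\big(k\,\Gamma(1-\frac1k)\big)$. Expanding in power series,
\[
\int_P\Psi'\,dA=\int_{|\zeta|<1}\psi'\,\overline{\phi'}\,dA=\frac{4\pi\sigma}{3\sqrt3\,\varrho_3\varrho_6}.
\]
Thus $\lambda=9\varrho_3\varrho_6/(4\pi\sigma)$, which is the stated formula. Numerically, $9\varrho_3\varrho_6/(4\pi)=1.4081\ldots$. The series for $\sigma$ alternates with decreasing terms, and its partial sums up to $k=5$ and $k=4$ give $0.9783<\sigma<0.9798$. The convergence of $N(1-J_*^N)$ to $\lambda$ follows from Theorem \ref{thm:main}.

\emph{Static priorities.} Jobs enter any given class at rate at most $\frac13+\frac13+\frac16=\frac56$. A class with high priority is served at rate one whenever it is nonempty. So the drift of the square of its queue length $Q_i$ is at most $C-Q_i/3$, and $\limsup_t\av{Q_i}\le C$ uniformly in $N$.

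The hypothesis of Proposition \ref{prop:confine} therefore holds for the triangle $P'$ spanned by the points $M_i$ of the three low priority classes. Three vertices of a regular hexagon span at most half of its area, so $|K|/|P'|\ge3/4$. Theorem \ref{thm:formula}(i) gives $\lambda'\ge(4\cdot\frac34)^{1/2}=\sqrt3$.
\end{proof}

\section{Proofs of Theorem \ref{thm:bar} and Lemmas \ref{lem:drift} and \ref{lem:barrier}}\label{sec:tech}

We begin with the dynamics of $(Z,V)$. Put $\gamma=s^{1-m}$. The condition $\kappa<1-2/m$ is equivalent to $(1-\kappa)(m-1)>1+\kappa$. Together with $\kappa\le1/3$, it gives
\begin{equation}\label{scales}
\gamma\log N\le C\eps/N,\qquad N\eps^3\ge1 .
\end{equation}
By Assumption \ref{ass:mom} and the bound $s\le N\eps$,
\[
\EE(v_a-s)^+\le C\gamma,\qquad \EE[v_a^2;\,v_a>s]\le Cs\gamma\le C\eps^2,\qquad \EE(v_a\wedge s)^3\le C(1+s^2\gamma)\le CN\eps^2 .
\]

Just before a completion of activity $a$ we have $V_a=0$. At the completion $V_a$ jumps to $v\wedge s$, and $Z$ jumps by
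\[
\xi=e_\iota-e_{i(a)}+(v\wedge s)R_a ,
\]
where $(\iota,v)$ is the newly revealed pair. The time and the type of the completion are determined by the information received before it. Given that information, $(\iota,v)$ has the law of $(\iota_a,v_a)$. Writing $\EE'$ for this conditional expectation, we have $|\xi|\le Cs$ and
\begin{equation}\label{moments}
|\EE'\xi|\le C\gamma,\qquad \EE'|\xi|^2\le C,\qquad \big|\EE'[\Pi\xi(\Pi\xi)^\top]-\Gamma_a\big|\le C\eps^2,\qquad \EE'|\xi|^3\le CN\eps^2 .
\end{equation}

Let $\omega=\sum_ax_a1_{\{V_a=0\}}$ be the effort spent on the truncated parts of jobs. Between completions,
\begin{equation}\label{flow}
\dot V_a=-x_a-x_a^\theta/N+O(\omega),\qquad \dot Z=-Rx-Rx^\theta/N+O(\omega).
\end{equation}
We have $\int_0^t\omega\le2\sum_a\sum_{k\le S_a(2t)+1}(v_a(k)-s)^+$. Wald's identity therefore gives
\begin{equation}\label{overrun}
\av{\omega}\le C\gamma .
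\end{equation}

For a smooth function $F$ of $(Z,V)$, let $\dot F$ be its time derivative between completions. Let $\clj F$ be the $\EE'$-mean of its jump at a completion. Then
\begin{equation}\label{dynkin}
\av{\dot F}+\frac1t\,\EE\sum_{\text{completions in }[0,t]}\clj F=\frac1t\,\EE\big[F(Z(t),V(t))-F(Z(0),V(0))\big].
\end{equation}
For fixed $N$ the right side is $O(1/t)$, because $(Z,V)$ is bounded. The expected number of terms in the sum is at most $Ct$.

\subsection{Proof of Theorem \ref{thm:bar}}

The variance of the workload accumulates at completions, at a rate that depends on the policy. We keep track of its deviation from the nominal rate $\Sigma$ by the matrix
\[
\Xi=G(Z)-\sum_a\mu_aV_a\Gamma_a ,
\]
which satisfies $|\Xi|\le CN$. We apply \eqref{dynkin} to
\[
F=N^2f(\widetilde W)+\tfrac12\tr\big(\Xi\,D^2f(\widetilde W)\big).
\]
Below, $\ell$ stands for $\ell(x)$, and derivatives of $f$ are evaluated at $\widetilde W$.

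\emph{Between completions.} By \eqref{flow} and Lemma \ref{lem:lp}(ii) and (iii),
\[
N\frac{d\widetilde W}{dt}=-\Pi Rx+\frac\beta N+O\Big(\frac\ell N+\omega\Big),\qquad
\dot\Xi=\Sigma(x)-G(Rx)+O\Big(\frac1N+\omega\Big)=\Sigma+O\Big(\ell+\frac1N+\omega\Big).
\]
In particular $N|d\widetilde W/dt|\le C(\ell+1/N+\omega)$ by Lemma \ref{lem:lp}(i). Using $|\Xi|\le CN$ and $|D^3f|\le C/\eps$, we find
\[
\dot F=\cll f-N\nabla f\cdot Rx+O\big(\eps^{-1}(\ell+1/N)+N\omega\big).
\]
Since $\eps^{-1}\le N\eps$, the bounds \eqref{scales} and \eqref{overrun} show that the average of the error term is at most $C\eps(1+N\av{\ell})$.

\emph{At a completion of activity $a$.} The point $\widetilde W$ jumps by $\Pi\xi/N$ within the convex set $P^\eps$. By Taylor's formula, $N^2f(\widetilde W)$ jumps by
\[
N\nabla f\cdot\Pi\xi+\tfrac12\,\Pi\xi\cdot D^2f\,\Pi\xi+O\big(|\xi|^3/(N\eps)\big).
\]
By \eqref{scales} and \eqref{moments}, this has conditional mean $\frac12\tr(\Gamma_aD^2f)+O(\eps)$.

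The jump of $\Xi$ is $\delta\Xi=G(\xi)-\mu_a(v\wedge s)\Gamma_a$. It has mean $-\Gamma_a+O(\gamma)$ and a bounded second moment. The second term of $F$ jumps by
\[
\tfrac12\tr(\delta\Xi\,D^2f)+\frac1{2N}\tr\big(\Xi\,D^3f[\Pi\xi]\big)+O\Big(\frac{|\delta\Xi|\,|\xi|}{N\eps}+\frac{|\xi|^2}{N\eps^2}\Big).
\]
This has conditional mean
\[
-\tfrac12\tr(\Gamma_aD^2f)+O\Big(\frac\gamma\eps+\frac1{N\eps^2}\Big)=-\tfrac12\tr(\Gamma_aD^2f)+O(\eps).
\]
The two leading terms cancel, so $|\clj F|\le C\eps$. The theorem now follows from \eqref{dynkin}. \qed

\subsection{Proof of Lemma \ref{lem:drift}}

Write $g=g(q)$, $y=y(q)$ and $p=\nabla u(\Pi q/N)$. The claim is equivalent to
\begin{equation}\label{pressure}
\bar r\cdot x+y\cdot Rx-\rho\ge c|g|-CN^{-2}.
\end{equation}
Let $I=\{i:q_i<3b\log N\}$. For large $N$ this is a proper subset of the buffers. Let $g^I$ agree with $g$ on $I$ and vanish elsewhere, so that $|g-g^I|\le CN^{-2}$.

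Define $z\in\Delta$ by setting the coordinates of $q$ in $I$ to zero and normalizing, and put $\bar p=\nabla u(\Pi z)$. Since $|z-q/N|\le Cb\log N/N$,
\begin{equation}\label{close}
|p-\bar p|\le C\eps/\log N .
\end{equation}
Let $\mathcal T_0\subset L$ be the cone generated by $K-\bar p$, and let $\mathcal T=\mathcal T_0+\RR\one$.

\emph{Step 1: If $g'\ge0$ is supported on $I$ and $-g'\in\mathcal T$, then $g'=0$.} Write $-g'=\bn+\tau\one$ with $\bn\in\mathcal T_0$. Since $g'\cdot z=0$, for every $z'\in\Delta$ we have
\[
\bn\cdot(\Pi z'-\Pi z)=\bn\cdot(z'-z)=-g'\cdot z'\le0 .
\]
Thus $\bn\in\cln(\Pi z)$. Also $\bar p+\eta\bn\in K$ for some $\eta>0$. Lemma \ref{lem:oblique}(ii) gives $\bn=0$. So $g'$ is a multiple of $\one$ that vanishes off $I$, and $g'=0$.

Because $K$ is a polytope, the cones $\mathcal T$ are closed, and only finitely many pairs $(I,\mathcal T)$ can occur. By compactness and homogeneity, Step 1 therefore implies
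\begin{equation}\label{angle}
\dist(-g^I,\mathcal T)\ge c|g^I|,
\end{equation}
with $c$ independent of $q$ and $N$.

\emph{Step 2: $H(y)-\rho\ge c|g|-CN^{-2}$.} Since $H\ge\rho$, we may assume $g^I\ne0$. By \eqref{angle} there is a unit vector $\nu$ with $-\nu\cdot g^I\ge c|g^I|$ and $\nu\cdot w\le0$ for all $w\in\mathcal T$. The latter property gives $\nu\cdot\one=0$ and
\[
\nu\cdot\bar p=h(\Pi\nu)\ge c|\Pi\nu| .
\]
By \eqref{close}, for $p'\in K$ and large $N$,
\[
\nu\cdot\big((1+\eps)p-p'\big)\ge\eps\,\nu\cdot\bar p+(1+\eps)\,\nu\cdot(p-\bar p)\ge\eps|\Pi\nu|\Big(c-\frac C{\log N}\Big)\ge0 .
\]
Hence $\nu\cdot(y-y_0-p'-\tau\one)\ge-\nu\cdot g\ge c|g|-CN^{-2}$ for all $p'\in K$ and $\tau\in\RR$. The claim follows from Lemma \ref{lem:lp}(iv).

\emph{Step 3: Unavailable activities.} If all activities are available, then $\bar r\cdot x+y\cdot Rx=H(y)$, and \eqref{pressure} is Step 2. Suppose that some activity $a$ is unavailable. Then $g_{i(a)}\ge(1-|\cla|/b)\log N$, while every coordinate of $g$ is at most $\log N$. So $|g|\ge\frac12\log N$ and $g\cdot R_a\ge-C$, and the index of $a$ is at most $C$. Excluding such activities lowers the contribution of each server to $H(y)$ by at most $C$. Therefore
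\[
\bar r\cdot x+y\cdot Rx\ge H(y)-C\ge H(y)-C|g|/\log N .
\]
Together with Step 2, this gives \eqref{pressure} for large $N$. \qed

\subsection{Proof of Lemma \ref{lem:barrier}}

Let $\Phi=\sum_ig_i(Z)$ and $\bar V=\sum_aV_a$. We apply \eqref{dynkin} to
\[
F=\Phi\cdot\Big(b-\frac{\bar V}{\log N}\Big).
\]
Since $s/b=1/\log N$, we have $g_i(Z)=g_i(Q)(1+O(1/\log N))$ and $\Phi\le C\log N$. Also $0\le\bar V\le Cs$.

Between completions, $\dot\Phi=-g(Z)\cdot\dot Z/b$. By \eqref{flow},
\begin{equation}\label{fdot}
\dot F=g(Q)\cdot Rx+O\Big(\frac{|g(Q)|}{\log N}+\omega\log N\Big).
\end{equation}

At a completion, $\Phi$ changes to $\Phi'=\sum_ig_i(Z)e^{-\xi_i/b}$. Since $|\xi|/b\le C/\log N$, we have $\Phi'\ge\Phi/2$. By \eqref{moments},
\[
\EE'(\Phi'-\Phi)\le C\Phi\,(\gamma/b+1/b^2)\le C\Phi/b^2 .
\]
The jump of $F$ is $(\Phi'-\Phi)(b-\bar V/\log N)-\Phi'\,(v\wedge s)/\log N$. Hence for large $N$,
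\[
\clj F\le\frac{C\Phi}b-\frac{c\,\Phi}{\log N}\le0 .
\]
By \eqref{dynkin}, $\av{\dot F}\ge-N^{-2}$ for large $t$. The lemma follows from \eqref{fdot}, \eqref{overrun} and \eqref{scales}. \qed

\appendix
\section{The static planning problem}

We prove Lemma \ref{lem:lp} using two classical facts. First, a linear program with a finite optimum has a strictly complementary pair of primal and dual optimal solutions \cite{GolTuc}. Second, the distance to a nonempty polyhedron is at most a constant times the largest violation of its defining inequalities \cite{Hof}. Since $H$ is a maximum of finitely many affine functions and $\{H\le\rho\}=y_0+K+\RR\one$, the second fact gives (iv).

(i) For $p\in K$ we have $\bar r\cdot x+(y_0+p)\cdot Rx\le H(y_0+p)=\rho$. This is the first inequality. The second follows because $K$ contains a ball of $L$ centered at $0$.

For the remaining parts, let $X_0$ be the face $\{x\in X:\ell(x)=0\}$. It contains every optimal plan. An affine map that vanishes on $X_0$ has norm at most $C\ell$ at the vertices of $X$, and hence on all of $X$ by convexity. So it suffices to show that the left sides of (ii) and (iii) vanish on $X_0$.

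(ii) Write $x=\sum_jx^{(j)}$, where $x^{(j)}$ is the part of $x$ that belongs to server $j$. The face $X_0$ is a product over the servers. Its $j$th factor consists of the allocations of server $j$ with $\bar r\cdot x^{(j)}+y_0\cdot Rx^{(j)}=\pi_j(y_0)$. This proves the claim about $\vartheta$. By (i), $\sum_j\Pi Rx^{(j)}$ vanishes on the product, so each summand is constant on its factor. Hence $\Pi Rx^\theta$ is constant on $X_0$, with value $-\beta$.

(iii) Let $(x^*,y)$ be a strictly complementary optimal pair with $y\in Y^*$. Let $X_y$ be the face of $X$ on which $\bar r\cdot x+y\cdot Rx=\rho$. By strict complementarity, every constraint of $X$ that is tight at $x^*$ is tight on all of $X_y$. Thus $x^*$ is in the relative interior of $X_y$. By (i), $X_0\subset X_y$. Since the face $X_0$ contains $x^*$, we have $X_0=X_y$.

Let $z$ be parallel to $X_0$ with $Rz=0$. For small $\tau$, the point $x^*+\tau z$ lies in $X_0$ and is an optimal plan. Assumption \ref{ass:ht} then gives $\Sigma(z)=0$. So there is a linear map $G$ with $\Sigma(z)=G(Rz)$ for all $z$ parallel to $X_0$. Taking $z=x-x^*$ gives $\Sigma(x)-\Sigma=G(Rx)$ on $X_0$. \qed

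\end{document}
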